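\documentclass[11pt]{article}

\usepackage[a4paper,DIV=11]{typearea}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\te}{\theta}
\newcommand{\eps}{\varepsilon}
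\newcommand{\1}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}

\begin{document}

\begin{flushleft}
\noindent\rule{\textwidth}{0.3pt}
\textbf{\textsf{\LARGE Universality of conformal measures and harmonic\\[2mm] functions for $\SL_n(\Z)$ and mapping class groups}}
\noindent\rule{\textwidth}{0.3pt}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
On $\SL_n(\Z)$, $n\geq 6$, and on mapping class groups of genus at least $3$, we construct symmetric, finitely supported random walks whose minimal Martin boundary contains every Polish space. More precisely, every metrizable Choquet simplex is a closed face of the simplex of positive harmonic functions, and hence of the simplex of conformal measures of the associated group extension.
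\end{abstract}

\section{Introduction}

For a mixing shift of finite type and a H\"older potential, Ruelle's theorem provides exactly one conformal measure and one positive eigenfunction. If the shift is extended by an infinite group $G$, these objects still exist, as Stadlbauer showed in \cite{St}, but they come in families. One would like to parametrise the extremal members of these families by a boundary of $G$. Abstractly, the answer is the minimal Martin boundary (see Shwartz \cite{Sh}), and the problem is to identify this space. Already for extensions of Bernoulli shifts, this is the classical problem of finding all minimal positive harmonic functions of a finitely supported random walk on $G$.

In the classical cases, the solution is geometric and finite-dimensional. On nilpotent groups the minimal functions are exponentials (Margulis \cite{Ma}). On non-elementary hyperbolic groups they correspond to the points of the Gromov boundary. This theorem of Ancona \cite{An} was extended to symmetric walks at the spectral radius by Gou\"ezel \cite{Go1}, and to group extensions by Bispo and Stadlbauer \cite{BS}. There are geometric descriptions as well for groups which are hyperbolic relative to virtually abelian subgroups (\cite{DGGP}), for Cartesian products of simple random walks on trees (\cite{PS}) and for Brownian motion on symmetric spaces of any rank (\cite{GJT}).

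For lattices of higher rank and for mapping class groups, the \emph{bounded} harmonic functions are well understood. They are described by the flag variety (Ledrappier \cite{Le}) and by Thurston's sphere of measured foliations (Kaimanovich and Masur \cite{KM}), respectively. Much less is known about the positive ones. Cordes, Dussaule and Gekhtman \cite{CDG} embedded the Morse boundary of a mapping class group into its Martin boundary, and they point out how little else is known about the latter. The purpose of this note is to show that, for these groups, there is no analogue of Ancona's theorem.

We call a probability measure $\mu$ on $G$ \emph{admissible} if its support is finite and generates $G$ as a semigroup. We write $\cH(G,\mu)$ for the simplex of positive $\mu$-harmonic functions with $h(\id)=1$. A simplex is called \emph{universal} if every metrizable Choquet simplex is affinely homeomorphic to one of its closed faces.

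\begin{theorem}\label{thm:main}
Let $G$ be one of the following groups.
\begin{enumerate}
\item A finitely generated subgroup of $\SL_n(\Z)$, $n\geq 6$, which contains a finite index subgroup of the block diagonal group $\SL_2(\Z)^{\lfloor n/2\rfloor}$. Examples are $\SL_n(\Z)$ itself, $\mathrm{Sp}_{2d}(\Z)$ for $d\geq 3$, and $\F_2\times\F_2\times\F_2$.
\item The mapping class group of an orientable surface of finite type and genus at least $3$.
\end{enumerate}
Then there is a symmetric admissible measure $\mu$ such that $\cH(G,\mu)$ is universal. In particular, every Polish space is homeomorphic to a closed subset of the minimal Martin boundary. The same holds for all measures with the same support which are sufficiently close to $\mu$.
\end{theorem}

So the minimal Martin boundary contains the Hilbert cube, and it does not embed into any finite-dimensional compactification of $G$. In dynamical terms, a symmetric extension of a full shift on finitely many symbols, with a potential depending on one coordinate, may have a universal simplex of conformal measures. For the group $G\ast\Z$, this happens at the spectral radius, which is the eigenvalue considered in \cite{St} (Corollary \ref{cor:rho}). Large families of conformal measures were known for graphs built for the purpose (Thomsen \cite{Th}), and pathological Martin boundaries for walks with unbounded jumps (Gou\"ezel \cite{Go2}). Here the group is prescribed and the jumps are bounded. However, the measure is constructed, and we do not decide what happens for simple random walk with respect to a standard generating set. The method needs three commuting free groups, so it says nothing about $\SL_n(\Z)$ for $3\leq n\leq 5$.

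The proof runs as follows. We choose $\mu$ so that the walk, conditioned on travelling along certain flats $\Z^d$ in $G$, rarely leaves them (Section \ref{sec:flats}). An abelian flat then carries a $(d-1)$-dimensional family of minimal functions $h_\te$, one for each direction in a small cone (Section \ref{sec:family}). This step is in the spirit of \cite{NS,DGGP}. The main point is the effect of translating $h_\te$ by an element which plants a distant box in the flat, inside of which paths have a larger weight (Section \ref{sec:box}). Directions close to the box are pulled towards it, most of the others are unchanged, and in between one obtains convex combinations. As $d-1\geq 2$, directions can be dragged around each other. It follows that any finite tuple of convex combinations of the $h_\te$ is approximated by a translate of a tuple of minimal functions from the same family, and this gives universality (Section \ref{sec:universal}). The geometry of the groups only enters in Section \ref{sec:examples}.

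\section{Group extensions and harmonic functions}

Let $\mu$ be admissible and $\lambda>0$. A function $h$ on $G$ is \emph{$\lambda$-harmonic} if $\sum_s\mu(s)h(gs)=\lambda h(g)$ for all $g$, and \emph{harmonic} if this holds with $\lambda=1$. We use the following facts from \cite[\S 7, \S 24]{Wo}. The positive $\lambda$-harmonic functions with $h(\id)=1$ form a metrizable Choquet simplex under pointwise convergence. It is non-empty if and only if $\lambda$ is at least the spectral radius $\rho$. Its extreme points are the \emph{minimal} functions. For $\lambda=1$ and a transient walk, they form the \emph{minimal Martin boundary}.

We abbreviate $\cH=\cH(G,\mu)$. By Harnack's inequality, the topology of $\cH$ is induced by a norm $\sum_g c_g|h(g)|$ with $c_g>0$, and distances in $\cH$ refer to such a norm. The group acts on $\cH$ by
\[ (g\cdot h)(g'):=h(g^{-1}g')/h(g^{-1}). \]
Each $g$ acts as a homeomorphism which maps segments onto segments. Hence it preserves minimality and commutes with taking closed convex hulls. The \emph{$h$-process} is the Markov chain which moves from $g$ to $gs$ with probability $\mu(s)h(gs)/h(g)$.

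\paragraph{Conformal measures.} Let $\sigma$ be the shift on $\Sigma=(\operatorname{supp}\mu)^{\N}$. Consider the group extension $T(x,g)=(\sigma x,gx_1)$ with potential $\varphi(x)=\mu(x_1)$ and Ruelle operator
\[ \cL_\varphi f(x,g)=\sum_s\mu(s)f(sx,gs^{-1}). \]
A measure $\nu$ for which $h(g):=\nu(\Sigma\times\{g\})$ is finite satisfies $\cL_\varphi^\ast\nu=\lambda\nu$ if and only if $h$ is $\lambda$-harmonic and
\[ \nu([s_1\ldots s_n]\times\{g\})=\lambda^{-n}\mu(s_1)\cdots\mu(s_n)\,h(gs_1\cdots s_n). \]
So the normalised conformal measures and the normalised positive $\lambda$-harmonic functions form the same simplex, and we only speak of the latter from now on.

\section{Flats and induced kernels}\label{sec:flats}

For $x\in\R^d$, we write $|x|$ for the $\ell^1$-norm, and we set $\1=(1,\ldots,1)$. For $g\in G$, $|g|$ is the word length with respect to a fixed finite symmetric generating set containing $\id$.

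Suppose that $a_1,b_1,\ldots,a_d,b_d\in G$, and that elements with different indices commute. Set $\cS:=\{s_1\cdots s_d: s_i\in\{a_i,b_i\}\}$. An \emph{environment} $\xi$ is a choice of $\xi_i(k)\in\{a_i,b_i\}$ for each $i\leq d$ and $k\in\Z$. It defines $\gamma_i:\Z\to G$ by $\gamma_i(0)=\id$ and $\gamma_i(k+1)=\gamma_i(k)\xi_i(k)$. For $x\in\Z^d$, set
\[ \gamma(x):=\gamma_1(x_1)\cdots\gamma_d(x_d),\qquad \xi(x):=\xi_1(x_1)\cdots\xi_d(x_d)\in\cS, \]
so that $\gamma(x+\1)=\gamma(x)\xi(x)$. The next definition asks for a height function which only these diagonal steps increase efficiently.

\begin{definition}\label{def:F}
A finitely generated, non-amenable group $G$ has \emph{property (F)} if there are $d\geq 3$, $K\geq 1$, $\delta>0$ and a subgroup $C$ such that, for each large $N$, there are elements $a_i,b_i$ as above and numbers $L_1,\ldots,L_d$ with $L:=\sum L_i\geq N$ and the following properties.

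The $a_i,b_i$ have length at most $KN$ and normalise $C$, the $2^{d+1}$ products $(s_1\cdots s_d)^{\pm1}$ are distinct, and $CA$ is virtually abelian, where $A:=\langle a_1,\ldots,a_d\rangle$. Moreover, for each environment there is a $K$-Lipschitz function $\beta:G\to\R$, constant on each coset $Cg$, such that
\begin{enumerate}
\item[(F1)] $|\gamma(x)^{-1}c\,\gamma(y)|\geq N|x-y|/K$ for all $x,y\in\Z^d$ and $c\in C$,
\item[(F2)] $|\beta(\gamma(x+e_i))-\beta(\gamma(x))-L_i|\leq K$ for all $x$ and $i$,
\item[(F3)] if $g\in G$, $s\in\cS\cup\cS^{-1}$ and $\beta(gs)-\beta(g)>(1-\delta)L$, then $g\in C\gamma(x)$ and $s=\xi(x)$ for some $x\in\Z^d$.
\end{enumerate}
\end{definition}

Until the end of Section \ref{sec:universal}, $G$ has property (F). We refer to $\bigcup_xC\gamma(x)$ as the \emph{flat} of $\xi$. By (F1), this union is disjoint. Given a random walk, let $\Pi_\xi(x,y)$ be the probability that the walk started in $\gamma(x)$ returns to the flat, and that its first return is in $C\gamma(y)$. Finally, set $w(b_1\cdots b_d):=\mathrm{e}=\exp(1)$, and $w(s):=1$ for the other $s\in\cS$.

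\begin{proposition}\label{prop:kernel}
For each $\eta>0$, there are $N$, a symmetric admissible $\mu$ and $\eps>0$ such that the following holds for each probability measure between $(1-\eps)\mu$ and $(1+\eps)\mu$. There is $\alpha\in\R^d$ such that the kernels $Q_\xi(x,y):=\Pi_\xi(x,y)e^{\alpha\cdot(y-x)}$ satisfy
\begin{equation}\label{eq:Q1}
\sum_y\big|Q_\xi(x,x+y)-w(\xi(x))\,\delta_{\1}(y)\big|\,e^{4|y|}\leq\eta .
\end{equation}
If $j\geq1$ and $\xi_i(x_i+k)=\xi'_i(x_i'+k)$ for all $i$ and $|k|<j$, then
\begin{equation}\label{eq:Q2}
\sum_y\big|Q_\xi(x,x+y)-Q_{\xi'}(x',x'+y)\big|\,e^{4|y|}\leq\eta e^{-j}.
\end{equation}
For the constant environment $\xi_i\equiv a_i$, we have $Q_\xi(x,x+y)=q(y)$, where $q$ is a probability measure whose support generates $\Z^d$ as a semigroup.
\end{proposition}

\begin{proof}
Let $\mu_0$ be uniform on the generating set and let $\eps\in(0,1)$. As $C$ is amenable, $\ell^2(C\backslash G)$ is weakly contained in the regular representation. So by Kesten's criterion, there is $m$ such that $\mu_0^{\ast m}$ has norm at most $\eps$ on $\ell^2(C\backslash G)$. Set $t:=1/(Km)$ and, for large $N\geq m$,
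\[ \mu_1:=e^{-tL}\sum_{s\in\cS}w(s)(\delta_s+\delta_{s^{-1}}),\qquad \mu:=(1-\mu_1(G))\,\mu_0^{\ast m}+\mu_1 . \]
We call the steps drawn from the first summand short and those from $\mu_1$ long. A measure between $(1-\eps)\mu$ and $(1+\eps)\mu$ is split in the same proportions.

Fix $\xi$. A long step is called \emph{regular} if it starts in some $C\gamma(x)$ and has increment $\xi(x)$. Let $\mathcal R(Cg,Cg')$ be the probability of moving from $Cg$ to $Cg'$ by a step which is not regular, multiplied by $e^{t(\beta(g')-\beta(g))}$. This factor is at most $\mathrm e$ for short steps and, by (F3), at most $e^{t(1-\delta)L}$ for the other ones. Hence, for $N$ large,
\[ \|\mathcal R\|_{\ell^2(C\backslash G)}\leq 2\mathrm{e}\,\eps+2^{d+2}\mathrm{e}\cdot e^{-t\delta L}\leq 6\eps . \]

First take $\alpha=t(L_1,\ldots,L_d)$. Regular steps begin and end in the flat. So a first return either is a single regular step or contains no regular step. The former contributes a number between $(1-\eps)w(\xi(x))$ and $(1+\eps)w(\xi(x))$ to $Q_\xi(x,x+\1)$. By (F2) and $tK\leq1$, the returns of the second kind with $n$ steps contribute at most $(6\eps)^ne^{|y|}$ to $Q_\xi(x,x+y)$. Since all steps have length at most $dKN$, (F1) forces $|y|\leq K'n$, where $K':=dK^2$. Therefore, for $j\geq 0$, the returns of the second kind with at least $j/K'$ steps contribute at most $\eps_1e^{-j}$ to $\sum_yQ_\xi(x,x+y)e^{5|y|}$, where
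\[ \eps_1:=\sum_{n\geq1}(6\eps)^n(2K'n+1)^de^{7K'n}\xrightarrow{\eps\to0}0 . \]
The contribution of the returns with fewer steps only depends on the cosets $C\gamma(x)^{-1}\gamma(x+y)$ with $|y|<j$, and hence only on the $\xi_i(x_i+k)$ with $|k|<j$.

This proves \eqref{eq:Q1} and \eqref{eq:Q2} with the weight $e^{5|y|}$ and with a constant which tends to $0$ with $\eps$. By the intermediate value theorem, we can add a multiple of $\1$ to $\alpha$, which also tends to $0$ with $\eps$, so that $q$ has mass one. Both estimates then hold as stated if $\eps$ is small. Finally, $q$ is irreducible because the walk on $G$ is.
\end{proof}

\paragraph{Choice of constants.} Fix $c=c(d)\in(0,1/100)$ such that, for any $\binom d2$ unit vectors $\mathbf n$ in a Euclidean space of dimension $d-1$, there is a unit vector $\mathbf u$ with $|\langle\mathbf u,\mathbf n\rangle|\geq10c$ for all of them. Such a $c$ exists since thin equatorial strips have small area. From now on, the constants in $O(\cdot)$ and $\ll$ only depend on $d$. We fix $\eta$, sufficiently small in terms of $d$ and $c$, and a measure as in Proposition \ref{prop:kernel}, which we denote by $\mu$.

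\section{A family of minimal harmonic functions}\label{sec:family}

In this section, the environment is constant, so that $\gamma(x)=a^x:=\prod a_i^{x_i}$ and the flat is $CA$. Set
\[ \Lambda(\te):=\log\sum_yq(y)e^{\te\cdot y},\qquad v:=\nabla\Lambda,\qquad \Theta:=\{\te:\Lambda(\te)=0,\ \|\te\|_\infty\leq\eta\}. \]
For $\|\te\|_\infty\leq2\eta$, \eqref{eq:Q1} gives $v(\te)=\1+O(\eta)$ and $\Lambda''(\te)=O(\eta)$. By irreducibility, $\Lambda''$ is positive definite. For $\te\in\Theta$, $q_\te(y):=q(y)e^{\te\cdot y}$ is a probability measure with mean $v(\te)$.

Let $F(g,x)$ be the probability that the walk started in $g$ visits $CA$ at some time $n\geq0$, and that the first such visit is in $Ca^x$. For $g\notin CA$, there is a path from $CA$ to $g$ which does not return to $CA$. Hence there are $x_g\in\Z^d$ and $K_g>0$ with
\begin{equation}\label{eq:dom}
F(g,x)e^{\alpha\cdot x}\leq K_g\,q(x-x_g)\quad\text{for all }x .
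\end{equation}
We may therefore define, for $\te\in\Theta$,
\[ h_\te(g):=\sum_xF(g,x)e^{(\alpha+\te)\cdot x}. \]
For $U\subset\Theta$, let $\cF(U)$ be the closed convex hull of $\{h_\te:\te\in U\}$.

\begin{lemma}\label{lem:minimal}
The map $\te\mapsto h_\te$ is a continuous injection of $\Theta$ into the extreme points of $\cH$. The $h_\te$-process almost surely visits $CA$ infinitely often, and the indices $x$ of the visited cosets $Ca^x$ perform the $q_\te$-walk.
\end{lemma}

\begin{proof}
The function $h_\te$ is harmonic outside $CA$ by construction, and on $CA$ because $\Lambda(\te)=0$. On $Ca^x$ it equals $e^{(\alpha+\te)\cdot x}$. Together with the definition of $h_\te$, this gives injectivity and the assertion on the process. Continuity follows from \eqref{eq:dom}.

As $h_\te$ is multiplicative on the group $CA$, the process observed on $CA$ is an irreducible random walk on a virtually abelian group. Its bounded harmonic functions are constant by the Choquet--Deny theorem. So if $h$ is harmonic and $0\leq h\leq h_\te$, then $h/h_\te$ is constant on $CA$, and hence on $G$ by optional stopping.
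\end{proof}

The next lemma identifies limits in $\cH$ from the direction of the associated processes. The ratio limit in its proof is a local form of the theorem of Ney and Spitzer \cite{NS}. We include the classical exchangeability argument, since $q$ only has some exponential moments.

\begin{lemma}\label{lem:direction}
Let $U\subset\Theta$ be compact and let $f_n\in\cH$ be constant on each coset $Cg$. Let $Z_n\subset\Z^d$ be finite sets such that each sequence $z_n\in Z_n$ tends to infinity, with $z_n/|z_n|$ accumulating only in $\{v(\te)/|v(\te)|:\te\in U\}$. If the $f_n$-process started in $\id$ visits $\bigcup_{z\in Z_n}Ca^z$ with probability tending to $1$, then all limit points of $(f_n)$ are in $\cF(U)$.
\end{lemma}

\begin{proof}
Set $\Gamma:=\sum_{k\geq0}q^{\ast k}$. The expected number of visits to $Ca^z$ from $g$ is
\[ \cG(g,z)=e^{-\alpha\cdot z}\sum_xF(g,x)e^{\alpha\cdot x}\,\Gamma(z-x). \]
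Suppose that $t_n\to\infty$ and $z_n/t_n\to v(\te)$. We claim that $\cG(\cdot,z_n)/\cG(\id,z_n)\to h_\te$.

Give each finite path from $0$ to $z_n$ its $q_\te$-weight. The total weight is at least $e^{-o(t_n)}$, by the law of large numbers and irreducibility. Fix $y$ and $\eps>0$. By Chernoff's bound, the paths whose length differs from $t_n$ by more than $\eps t_n$ have weight exponentially small in $t_n$. So do the remaining paths in which the frequency of the step $y$ differs from $q_\te(y)$ by more than $\eps$. Given the length, the steps are exchangeable. Hence the proportion of the weight carried by paths with first step $y$ converges to $q_\te(y)$, that is,
\[ q(y)\Gamma(z_n-y)/\Gamma(z_n)\to q(y)e^{\te\cdot y}. \]
By Scheff\'e's lemma, this convergence holds in $\ell^1(\Z^d)$. It also applies to $z_n-x$ for each fixed $x$, so $\Gamma(z_n-x)/\Gamma(z_n)\to e^{\te\cdot x}$ by irreducibility. The claim now follows from \eqref{eq:dom}.

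Let $f_n^\ast(g)$ be $f_n(g)$ times the probability that the $f_n$-process from $g$ visits $\bigcup_{z\in Z_n}Ca^z$. This is the reduced function of $f_n$ on a finite subset of $C\backslash G$. By the Riesz decomposition, it is a non-negative linear combination of the $\cG(\cdot,z)$, $z\in Z_n$. The difference $f_n-f_n^\ast$ is non-negative, is harmonic on any given ball for $n$ large, and tends to $0$ in $\id$. So it tends to $0$ pointwise by Harnack's inequality, and the lemma follows from the claim.
\end{proof}

\paragraph{Coordinates on $\Theta$.} Near $0$, the set $\Theta$ is a smooth hypersurface with tangent space $\mathbb E=v(0)^\perp$. Endow $\mathbb E$ with the scalar product $\langle\cdot,\cdot\rangle=\frac12\Lambda''(0)$, and define $\chi:\Theta\to\mathbb E$ by
\[ \langle\chi(\te),\zeta\rangle=\tfrac12\sum_k\zeta_k\,v_k(0)\log\frac{v_k(\te)}{v_k(0)}\qquad(\zeta\in\mathbb E). \]
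The derivative of $\chi$ at $0$ is the identity. For $i<j$, let $\mathbf n_{ij}=\kappa_{ij}(v_j(0)e_i-v_i(0)e_j)$, where $\kappa_{ij}>0$ is chosen to make it a unit vector in $\mathbb E$. Set
\[ \varrho(p,\te):=\|\chi(p)-\chi(\te)\|,\quad \varrho_{ij}(p,\te):=|\langle\mathbf n_{ij},\chi(p)-\chi(\te)\rangle|,\quad D(p,\te):=(p-\te)\cdot v(p). \]
Note that $\varrho_{ij}(p,\te)=0$ if and only if $v_i/v_j$ takes the same value in $p$ and $\te$. One may think of $D(p,\te)$ as the cost for the $q_\te$-walk of travelling in the direction $v(p)$.

\begin{lemma}\label{lem:chart}
For all $p,\te$ in a neighbourhood of $0$ in $\Theta$, the following holds.
\begin{enumerate}
\item $0.99\,\varrho(p,\te)^2\leq D(p,\te)\leq1.01\,\varrho(p,\te)^2$.
\item For $i<j$, there is $\zeta\in\Theta$ with $\zeta_k=\te_k$ for $k\neq i,j$ and $(\zeta-\te)\cdot v(p)\geq\frac12\varrho_{ij}(p,\te)^2$.
\end{enumerate}
\end{lemma}

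\begin{proof}
Part 1 is Taylor's formula for $\Lambda$ at $p$, since $\Lambda(p)=\Lambda(\te)$. For part 2, let $\zeta(s)$ solve $\zeta'=\kappa_{ij}(v_j(\zeta)e_i-v_i(\zeta)e_j)$ with $\zeta(0)=\te$. As $\zeta'\cdot v(\zeta)=0$, this curve stays in $\Theta$ for small $s$, and $\zeta''\cdot v(\zeta)=-\Lambda''(\zeta)(\zeta',\zeta')$. Set $\phi(s):=(\zeta(s)-\te)\cdot v(p)$. As $p,\te,s\to0$, we obtain $\phi''(s)=-2+o(1)$ and
\[ |\phi'(0)|=\kappa_{ij}\,|v_j(\te)v_i(p)-v_i(\te)v_j(p)|=(2+o(1))\,\varrho_{ij}(p,\te). \]
Hence $\phi(s)=(1+o(1))\varrho_{ij}(p,\te)^2$ for one of the values $s=\pm\varrho_{ij}(p,\te)$.
\end{proof}

We write $B(p,r)$ for closed $\varrho$-balls in a neighbourhood of $0$ on which $\chi$ is a chart and Lemma \ref{lem:chart} holds. Fix $R_0$ such that $B(0,2R_0)$ is compactly contained in this neighbourhood, and let $\D$ be the interior of $B(0,R_0)$. Through $\chi$, we regard $\D$ as a Euclidean ball of dimension $d-1\geq2$.

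\section{Translates of harmonic functions}\label{sec:box}

For $p\in\D$, $r>0$ and $M\in\N$, set
\[ P_i:=\lfloor Mv_i(p)\rfloor,\qquad \ell:=\lfloor r^2M\rfloor,\qquad g_M:=\prod_{i=1}^da_i^{P_i}\,b_i^{\ell}\,a_i^{-P_i-\ell}. \]
We say that $\te$ is \emph{clear of} $(p,r)$ if $\varrho_{ij}(p,\te)\geq cr$ for all $i<j$. It is \emph{far from} $(p,r)$ if, in addition, $\varrho(p,\te)\geq1.1\,r$. The following is the central estimate of this note.

\begin{proposition}\label{prop:box}
There is $r_0>0$ with the following property. Let $p\in\D$ and $r\leq r_0$. Suppose that, along a sequence $M\to\infty$, we have $\te_M\to\te_\infty$ in $\D$ and $g_M\cdot h_{\te_M}\to h$.
\begin{enumerate}
\item If $\varrho(p,\te_M)\leq0.9\,r$ for all $M$, then $h\in\cF(B(p,cr))$.
\item If all $\te_M$ are clear of $(p,r)$, then $h\in\cF(B(p,cr)\cup\{\te_\infty\})$.
\item If all $\te_M$ are far from $(p,r)$, then $h=h_{\te_\infty}$.
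\end{enumerate}
\end{proposition}

Before giving the proof, we rewrite the problem in terms of paths in $\Z^d$. We write $\te=\te_M$. All estimates hold for $M$ large, uniformly in $\te$. Let $I_i:=[P_i,P_i+\ell)\cap\Z$, let $\xi$ be the environment with $\xi_i(k)=b_i$ exactly for $k\in I_i$, and set $Q:=Q_\xi$. We need the box $\cB:=\prod I_i$ and the sets
\[ \cO:=\{x:x_i\geq P_i+\ell\ \ \forall i\},\quad \cN_{ij}:=\{x:\dist(x_i,I_i)\leq\ell,\ \dist(x_j,I_j)\leq\ell\},\quad \cN:=\bigcup_{i<j}\cN_{ij}. \]
Observe that $\cB\subset\cN$, and that $w(\xi(x))=1$ outside $\cB$.

By a \emph{complete path} we mean a sequence $x^0,\ldots,x^n$ in $\Z^d$ of which exactly the last point is in $\cO$. Its weight is $e^{\te\cdot x^n}\prod_kQ(x^k,x^{k+1})$. Let $W_x$ be the total weight of the complete paths from $x$, and $W_x[\,\cdot\,]$ the weight of those with a given property.

For $x\in\cO$, we have $\gamma(x)=g_Ma^x$, so $h_\te(g_M^{-1}\,\cdot\,)$ equals $e^{(\alpha+\te)\cdot x}$ on $C\gamma(x)$. Since all coordinates of $v(\te)$ are positive, Lemma \ref{lem:minimal} shows that the $(g_M\cdot h_\te)$-process almost surely visits such a coset. Hence, if this process is started in $\id$ and observed on the flat of $\xi$ up to its first visit to $\cO$, then its law is $W_0[\,\cdot\,]/W_0$.

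We estimate weights by stopping superharmonic functions. Set
\[ \kappa:=10\eta,\qquad m_i(k):=e^{-\dist(k,I_i)},\qquad \tau_i(x):=\sum_{k\geq x_i}m_i(k)\in[0,\ell+2],\qquad\tau:=\sum_i\tau_i, \]
and $\Phi_\zeta(x):=\exp(\zeta\cdot x+\kappa\tau(x))$. Then $e^{\zeta\cdot x}\leq\Phi_\zeta(x)\leq e^{\zeta\cdot x+O(\eta\ell)}$.

\begin{lemma}\label{lem:super}
If $\|\zeta\|_\infty\leq2\eta$, then $Q\Phi_\zeta\leq e^{\Lambda(\zeta)}\Phi_\zeta$ outside $\cB$. If $\zeta\in\Theta$, then $Q(\Phi_\zeta e^{\tau_1})\leq\Phi_\zeta e^{\tau_1}$ everywhere.
\end{lemma}

\begin{proof}
Let $\Psi$ be $\kappa\tau$ or $\kappa\tau+\tau_1$. Fix $x$ and set $\Delta(y):=\Psi(x+y)-\Psi(x)$, $u:=-\Delta(\1)$ and $m:=\sum_im_i(x_i)$. Then $\kappa m\leq u\leq2$. Moreover, $|\Delta(y)|\leq\min(1.1|y|,\,u|y|e^{|y|})$, so that $|e^{\Delta(y)}-1|\leq ue^{3|y|}$. By \eqref{eq:Q1},
\[ \sum_yq(y)e^{\zeta\cdot y+\Delta(y)}\leq e^{\Lambda(\zeta)}+e^{\zeta\cdot\1}(e^{-u}-1)+\eta u\leq e^{\Lambda(\zeta)}-u/3 . \]
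If $x\notin\cB$, then by \eqref{eq:Q1} and \eqref{eq:Q2}, replacing $q(y)$ by $Q(x,x+y)$ changes the sum by at most $2\eta m\leq u/3$. If $x\in\cB$ and $\Psi=\kappa\tau+\tau_1$, then $u=1+\kappa d$. For $\zeta\in\Theta$, the sum for $Q$ is then at most $e^{\zeta\cdot\1-\kappa d}+\eta\leq1$.
\end{proof}

Outside $\cN$, we need a comparison function without the error $e^{O(\eta\ell)}$.

\begin{lemma}\label{lem:fine}
There is a function $f(x)=e^{\te\cdot x}\prod_i\psi_i(x_i)$ with
\begin{equation}\label{eq:psi}
|\log(\psi_i(k+1)/\psi_i(k))|\leq\kappa\,m_i(k),\qquad\lim_{k\to+\infty}\psi_i(k)=1,
\end{equation}
such that the following holds. Set $\omega(x):=\sum_i(P_i+\ell-x_i)^+$ and $f_\pm:=fe^{\pm\omega/M^2}$. Then, outside $\cN\cup\cO$,
\[ Qf_+\leq\big(1-\tfrac1{2M^2}\big)f_+,\qquad Qf_-\geq f_- . \]
\end{lemma}

\begin{proof}
Let $Q_i$ be the kernel of the environment which agrees with $\xi$ in the $i$-th coordinate and is constant equal to $a_j$ in each other one. By \eqref{eq:Q2}, $Q_i(x,x+y)$ only depends on $y$ and $k=x_i$. Take a sequence $\vartheta$ in the compact convex set $\prod_k[-\kappa m_i(k),\kappa m_i(k)]$, and let $\psi(k):=\exp(-\sum_{l\geq k}\vartheta_l)$. Define $E_k(\vartheta)$ by
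\[ \sum_yQ_i(x,x+y)\,e^{\te\cdot y}\,\frac{\psi(k+y_i)}{\psi(k)}=1+e^{\te\cdot\1}(e^{\vartheta_k}-1)+E_k(\vartheta). \]
As in the previous proof, $|E_k(\vartheta)|\leq(\eta\kappa+2\eta)m_i(k)$. Hence $\vartheta\mapsto(\log(1-e^{-\te\cdot\1}E_k(\vartheta)))_k$ maps this set continuously into itself. A fixed point, which exists by the Schauder--Tychonoff theorem, gives $\psi_i$ with \eqref{eq:psi} such that $e^{\te\cdot x}\psi_i(x_i)$ is $Q_i$-harmonic.

If $x\notin\cN$, there is $i$ with $\dist(x_j,I_j)>\ell$ for all $j\neq i$. Comparing $Q$ with $Q_i$ by \eqref{eq:Q2}, and using \eqref{eq:psi} for $j\neq i$, we obtain $Qf(x)=(1+O(e^{-\ell}))f(x)$. If also $x\notin\cO$, then $\omega(x+\1)\leq\omega(x)-1$, while always $|\omega(x+y)-\omega(x)|\leq|y|$. By \eqref{eq:Q1}, it follows that
\[ \pm\big(Qf_\pm(x)/f_\pm(x)-1\big)\leq O(e^{-\ell})-(1-O(\eta))M^{-2}. \qedhere \]
\end{proof}

By \eqref{eq:psi}, $f(x)=e^{\te\cdot x+O(\eta\ell)}$ everywhere and $f(x)\asymp e^{\te\cdot x}$ on $\cO$. So stopping in $\cO$ gives
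\begin{equation}\label{eq:apriori}
W_x\leq e^{\te\cdot x+\ell+O(\eta\ell)},\qquad W_x[\text{avoids }\cB]\leq e^{\te\cdot x+O(\eta\ell)},\qquad W_x[\text{avoids }\cN]\ll f_+(x).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:box}]
\emph{Step 1: paths through the box.} For $x\in\cB$, we have $x=Mv(p)+O(\ell)$, and hence $(\te-p)\cdot x=-MD(p,\te)+O(\eta\ell)$. Stopping $\Phi_p$ at the first visit to $\cB$ and then applying \eqref{eq:apriori}, we obtain for each $z$ that
\begin{equation}\label{eq:boxupper}
W_z[\text{meets }\cB]\leq\exp\big(p\cdot z+\ell-MD(p,\te)+O(\eta\ell)\big).
\end{equation}
For a lower bound, run the $q_p$-walk for $n'=M-\lceil\eta\ell\rceil$ steps. With probability tending to $1$, it is within $o(M)$ of $kv(p)$ at each time $k\leq n'$. Along such paths, $Q(x,x+y)e^{p\cdot y}$ and $q_p(y)$ differ in $\ell^1$ by an amount exponentially small in $M$, by \eqref{eq:Q2}. So the $Q$-weights of these paths, multiplied by $e^{p\cdot z}$ with $z$ the end point, add up to at least $1/2$. Each such $z$ satisfies $P_i-2\eta\ell\leq z_i<P_i$. Continue from $z$ with steps equal to $\1$. This reaches $\cO$ after $\ell+O(\eta\ell)$ steps, of which $\ell+O(\eta\ell)$ start in $\cB$. By \eqref{eq:Q1},
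\begin{equation}\label{eq:boxlower}
W_0\geq\exp\big(\ell-MD(p,\te)-O(\eta\ell)\big).
\end{equation}

\emph{Step 2: the case where $\te$ is clear.} For $x\in\cN$, let $H(x)$ be the $Q$-weight of the paths from $0$ to $x$ which avoid $\cN\cup\cO$ before their last point. Given $i<j$, take $\zeta$ from part 2 of Lemma \ref{lem:chart}. Stopping $\Phi_\zeta$ gives $\sum_xH(x)e^{\zeta\cdot x}\leq e^{O(\eta\ell)}$. As $\zeta-\te$ is supported on $\{i,j\}$, we have $(\zeta-\te)\cdot x\geq c^2\ell/2-O(\eta\ell)$ on $\cN_{ij}$. Therefore $\sum_xH(x)e^{\te\cdot x}\leq e^{-c^2\ell/3}$ and, by \eqref{eq:apriori},
\begin{equation}\label{eq:ridge}
W_0[\text{meets }\cN,\text{ avoids }\cB]\leq e^{-c^2\ell/4}.
\end{equation}
Now stop $f_-$ in $\cN\cup\cO$. The paths which have not stopped after $k$ steps contribute at most $(1-\frac1{2M^2})^kf_+(0)$, which tends to $0$. Hence $f_-(0)\ll W_0+\sum_xH(x)f(x)$. The last sum is at most $e^{-c^2\ell/4}$, whereas $f_-(0)\asymp f(0)=e^{O(\eta\ell)}$. Thus
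\begin{equation}\label{eq:direct}
W_0\gg f(0)\geq e^{-O(\eta\ell)}.
\end{equation}

\emph{Step 3: the initial direction.} Set $n:=\lfloor M/2\rfloor$. The map $(t,\te')\mapsto tv(\te')$ is a diffeomorphism from $(0,\infty)\times B(0,2R_0)$ onto its image. So there is $\eps\in(0,1/10)$, independent of $p$, $r$, $\te$ and $M$, such that each $z$ with $|z-nv(\te)|\leq\eps M$ can be written as
\[ z=t_z\,v(\te_z),\qquad t_z\geq M/3,\quad\te_z\in B(0,2R_0). \]
Call a complete path from $0$ \emph{straight} if it has more than $n$ steps and $|x^k-kv(\te)|\leq\eps M$ for all $k\leq n$. Points satisfying this inequality have all coordinates below $0.7M$, while $P_i\geq0.9M$. So a path which is not straight violates it at a first time $k\leq n$, and avoids $\cB$ before that time.

Let $\eps':=\min(\eta,\eps/(2d))$ and $c_0:=\eps\eps'/(2d)$. For $\zeta=\te\pm\eps'e_i$, we have $\Lambda(\zeta)\leq\pm\eps'v_i(\te)+\eps'^2$. Hence, for one of these $2d$ vectors,
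\[ \te\cdot x^k\leq\zeta\cdot x^k-k\Lambda(\zeta)-c_0M . \]
Stop $e^{-k\Lambda(\zeta)}\Phi_\zeta(x^k)$ at this time and apply \eqref{eq:apriori}. With $r_0:=\min(R_0,\sqrt{c_0}/2)$, this gives
\begin{equation}\label{eq:straight}
W_0[\text{not straight}]\leq e^{-c_0M+2\ell}\leq e^{-2\ell}.
\end{equation}
Next, let $|z-nv(\te)|\leq\eps M$. Then $\tau(z)=\tau(0)+o(1)$ and, by \eqref{eq:psi}, $f_+(z)\ll f(0)e^{\te\cdot z}$. The initial pieces $x^0,\ldots,x^n=z$ of straight paths have total $Q$-weight at most $\Phi_{\te_z}(0)/\Phi_{\te_z}(z)\leq2e^{-\te_z\cdot z}$. Moreover, for $\zeta\in\D$,
\[ (\te_z-\zeta)\cdot z=t_zD(\te_z,\zeta)\geq M\varrho(\te_z,\zeta)^2/4 . \]
We use this with $\zeta=\te$ and \eqref{eq:apriori}, and with $\zeta=p$, \eqref{eq:boxupper} and \eqref{eq:boxlower}. This yields
\begin{align}
W_0[\text{straight},\ x^n=z,\text{ avoids }\cN]&\ll f(0)\exp\big(-M\varrho(\te_z,\te)^2/4\big),\label{eq:dir1}\\
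W_0[\text{straight},\ x^n=z,\text{ meets }\cB]&\leq W_0\exp\big(-M\varrho(\te_z,p)^2/4+O(\eta\ell)\big).\label{eq:dir2}
\end{align}

\emph{Step 4: conclusion.} Among the $O(M^d)$ points $z$ with $|z-nv(\te)|\leq\eps M$, let $Z'$ consist of those with $\varrho(\te_z,p)\leq cr$, and $Z''$ of those with $\varrho(\te_z,\te)\leq M^{-1/4}$. Call a set of paths negligible if its weight is $o(W_0)$. By \eqref{eq:dir2}, and as $\eta$ is small compared to $c^2$, the straight paths which meet $\cB$ and have $x^n\notin Z'$ are negligible.

In case 1, \eqref{eq:boxlower} and Lemma \ref{lem:chart} give $W_0\geq e^{\ell/10}$. By \eqref{eq:apriori} and \eqref{eq:straight}, the paths which avoid $\cB$ or are not straight are negligible. So $x^n\in Z'$ with probability tending to $1$.

In case 2, \eqref{eq:direct} shows that the paths in \eqref{eq:ridge} and \eqref{eq:straight} are negligible. So are those in \eqref{eq:dir1} with $z\notin Z''$. Hence $x^n\in Z'\cup Z''$ with probability tending to $1$.

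In case 3, \eqref{eq:boxupper} gives in addition that $W_0[\text{meets }\cB]\leq e^{-\ell/10}$. So $x^n\in Z''$ with probability tending to $1$.

Since $\gamma(z)=a^z$ for $z\in Z'\cup Z''$, Lemma \ref{lem:direction} finishes the proof in each case.
\end{proof}

\section{The universality theorem}\label{sec:universal}

For compact subsets $U_j,V_j$ of $\D$, write $(U_1,\ldots,U_k)\rightsquigarrow(V_1,\ldots,V_k)$ if, for all open sets $N_j\supset\cF(V_j)$ in $\cH$, there is a single $g\in G$ with $g\cdot\cF(U_j)\subset N_j$ for all $j$. As $G$ acts by homeomorphisms, this relation is transitive. We identify points with one-point sets.

\begin{lemma}\label{lem:contract}
Let $r\leq r_0$, $B(p,r)\subset\D$ and $U\subset B(p,0.9r)$. If all points of $V_1,\ldots,V_k$ are far from $(p,r)$, then $(U,V_1,\ldots,V_k)\rightsquigarrow(p,V_1,\ldots,V_k)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:box} and compactness, the distance from $g_M\cdot h_\te$ to $\cF(B(p,cr))$ tends to $0$ uniformly in $\te\in U$. Likewise, the distance to $\cF(V_j)$ tends to $0$ uniformly in $\te\in V_j$. Closed metric neighbourhoods of convex sets are convex, so
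\[ (U,V_1,\ldots,V_k)\rightsquigarrow(B(p,cr),V_1,\ldots,V_k). \]
The new tuple satisfies the hypothesis with $2cr$ in place of $r$. Now iterate, and use that $\cF(B(p,s))$ shrinks to $h_p$ as $s\to0$.
\end{proof}

A tuple of points is \emph{generic} if no $\varrho_{ij}$ vanishes on two of its entries. The next lemma is the reason for requiring $d\geq3$.

\begin{lemma}\label{lem:move}
If $(\te_1,\ldots,\te_k)\in\D^k$ is generic, then $(\te_1,\ldots,\te_k)\rightsquigarrow(\te_1',\ldots,\te_k')$ for all $\te'_1,\ldots,\te_k'\in\D$.
\end{lemma}

\begin{proof}
By continuity of $\te\mapsto h_\te$, we may assume that the $2k$ points together are generic. We move one point at a time. Let $Y$ be the set of the $k-1$ points which stay, and consider the finitely many hyperplanes $\{\varrho_{ij}(\cdot,y)=0\}$, $y\in Y$. As $\dim\D\geq2$, the old and the new position of the moving point are joined by a polygonal path in $\D\setminus Y$ which meets these hyperplanes finitely often, one at a time and orthogonally.

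For small $r$, subdivide this path by points $p_l$ with $\varrho(p_l,p_{l+1})\leq0.9r$ which have distance at least $r/4$ from all the hyperplanes. The points of $Y$ are then far from each $(p_l,r)$. So Lemma \ref{lem:contract} moves $p_l$ to $p_{l+1}$ and leaves $Y$ in place.
\end{proof}

\begin{proposition}\label{prop:dense}
Let $\cA_k\subset\cH^k$ be the closure of $\{(g\cdot h_{\te_1},\ldots,g\cdot h_{\te_k}):g\in G,\ \te_j\in\D\}$. Then $\cF(\D)^k\subset\cA_k$ for all $k$.
\end{proposition}

\begin{proof}
We first show that, for $\te_1,\ldots,\te_k\in\D$ and $h$ in the segment $[h_{\te_1},h_{\te_2}]$,
\begin{equation}\label{eq:segment}
(h,h_{\te_1},\ldots,h_{\te_k})\in\cA_{k+1}.
\end{equation}
Choose a generic tuple $(p,y_1,\ldots,y_k)$ and a unit vector $\mathbf u\in\mathbb E$ with $|\langle\mathbf u,\mathbf n_{ij}\rangle|\geq10c$ for all $i<j$. Choose $r\leq r_0$ so small that $B(p,2r)\subset\D$ and that the $y_j$ are far from $(p',r)$ for every $p'\in B(p,r)$. In the chart $\chi$, set
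\[ U:=B(p,cr),\qquad J:=\{p+s\mathbf u:0.9r\leq s\leq1.1r\},\qquad p':=p+r\mathbf u . \]
Apply Lemma \ref{lem:contract} for $(p,2cr)$, then for $(p',r/5)$, and finally Lemma \ref{lem:move}. With $y=(y_1,\ldots,y_k)$, we obtain
\[ (U,J,y)\rightsquigarrow(p,J,y)\rightsquigarrow(p,p',y)\rightsquigarrow(\te_1,\te_2,\te_1,\ldots,\te_k). \]
So, given $\eps>0$, some $g$ maps $\cF(U)$, $\cF(J)$ and $h_{y_j}$ into the open $\eps$-balls around $h_{\te_1}$, $h_{\te_2}$ and $h_{\te_j}$, respectively. It then maps $\cF(U\cup J)$ into the open $\eps$-neighbourhood of $[h_{\te_1},h_{\te_2}]$.

All points of $J$ are clear of $(p,r)$. One end point of $J$ lies in $B(p,0.9r)$ and the other is far from $(p,r)$. Take $g_M$ for $(p,r)$ with $M$ large. By Proposition \ref{prop:box}, $gg_M\cdot h_{y_j}$ is $\eps$-close to $h_{\te_j}$. By the same proposition, the arc $\{gg_M\cdot h_\te:\te\in J\}$ stays $\eps$-close to $[h_{\te_1},h_{\te_2}]$, and its ends are $\eps$-close to $h_{\te_1}$ and $h_{\te_2}$. As $\eps\to0$, any Hausdorff limit of these arcs is a connected subset of the segment which contains both end points. It is therefore the whole segment, and \eqref{eq:segment} follows.

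The sets $\cA_k$ are closed and $G$-invariant, and $G$ maps segments onto segments. So by \eqref{eq:segment}, adding to a tuple in $\cA_k$ a convex combination of two of its entries gives a tuple in $\cA_{k+1}$. Repeating this and deleting entries, we reach every tuple of finite convex combinations of the $h_\te$, $\te\in\D$.
\end{proof}

\begin{theorem}\label{thm:universal}
If $G$ has property (F), then $\cH(G,\mu)$ is universal for some symmetric admissible $\mu$, and for all nearby measures with the same support. For these measures, every Polish space is homeomorphic to a closed subset of the minimal Martin boundary.
\end{theorem}

\begin{proof}
We work with any of the measures fixed in Section \ref{sec:flats} and use a standard approximation argument. By a theorem of Lazar and Lindenstrauss \cite{LL}, a metrizable Choquet simplex $\Delta$ is an inverse limit of finite-dimensional simplices $\Delta_n$ under affine surjections $\pi_n:\Delta_{n+1}\to\Delta_n$. Let $\mathrm{pr}_n:\Delta\to\Delta_n$ be the projections.

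We construct affine maps $\iota_n:\Delta_n\to\cH$ and $g_n\in G$ such that $\iota_n$ sends the vertices to distinct functions of the form $g_n\cdot h_\te$, $\te\in\D$. The first map is arbitrary. Given $\iota_n$, the map $\iota_n\circ\pi_n$ takes values in $g_n\cdot\cF(\D)$. Apply Proposition \ref{prop:dense} to the images of the vertices, translated by $g_n^{-1}$, and perturb the parameters $\te$ to make them distinct. This gives $\iota_{n+1}$ as close to $\iota_n\circ\pi_n$ as we like. Hence we can arrange that the maps $j_n:=\iota_n\circ\mathrm{pr}_n$ converge uniformly to a continuous affine map $j$ with $\sup\|j-j_n\|<\delta_n$, where $\delta_n\in(0,1/n)$ may be chosen after $\iota_n$.

As $\cH$ is a simplex and the vertices are sent to distinct extreme points, $\iota_n$ is injective and $F_n:=j_n(\Delta)$ is a closed face. By compactness, we may choose $\delta_n$ with the following two properties.
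\begin{enumerate}
\item If $\mathrm{pr}_m(x)$ and $\mathrm{pr}_m(y)$ have distance at least $1/n$ for some $m\leq n$, then $\|j_n(x)-j_n(y)\|>2\delta_n$.
\item If $h,h'\in\cH$ and $(h+h')/2$ is $\delta_n$-close to $F_n$, then $h$ is $1/n$-close to $F_n$.
\end{enumerate}
By the first property, $j$ is injective. By the second, $(h+h')/2\in j(\Delta)$ implies that $h$ is $2/n$-close to $j(\Delta)$ for every $n$. So $j(\Delta)$ is a closed face.

The extreme points of a closed face form a closed subset of the extreme boundary of $\cH$. By Haydon's theorem \cite{Ha}, every non-empty Polish space is the extreme boundary of a metrizable Choquet simplex. This proves the last assertion.
\end{proof}

\section{Applications and examples}\label{sec:examples}

By Theorem \ref{thm:universal}, Theorem \ref{thm:main} follows from Propositions \ref{prop:mcg} and \ref{prop:sl} below. In this section, bounded quantities and $O(1)$ may depend on the group and on the elements $\su,\sv$ chosen below, but not on $N$, $R$ or the environment.

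\paragraph{A single factor.} Let a group $H$ act on a Gromov hyperbolic geodesic space $(X,o)$ with the WPD property of \cite{BF}. By \cite[Propositions 2 and 6]{BF}, there is an infinite sequence of hyperbolic elements of $H$ with the following property. Let $\su,\su'$ be members of the sequence, and suppose that $g\in H$ maps a segment of the quasi-axis of $\su^{\pm1}$ into a given neighbourhood of the quasi-axis of $\su'$, respecting the orientation. If the segment is long enough, then
\begin{equation}\label{eq:BF}
\text{the sign is }+,\quad \su=\su',\quad\text{and }g\text{ fixes both end points of the quasi-axis.}
\end{equation}
Moreover, an element fixing these end points commutes with a power of $\su$.

Let $\su,\sv$ be two distinct members. The group $E$ fixing their four end points is finite by WPD. After replacing $\su,\sv$ by powers, they centralise $E$ and freely generate a free group. With $\|\cdot\|$ the stable translation length and $R$ large, set
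\[ \mathsf U:=\su^{\lfloor R/\|\su\|\rfloor},\qquad\mathsf V:=\sv^{\lfloor R/\|\sv\|\rfloor},\qquad a:=\mathsf U\mathsf V^2,\qquad b:=\mathsf U^2\mathsf V. \]
Both $a$ and $b$ move $o$ by $3R+O(1)$. Given $\xi\in\{a,b\}^{\Z}$, define $\gamma(k)$ as in Section \ref{sec:flats}. Reading the word $\xi$ gives a broken line through the points $\gamma(k)o$, which we call the \emph{track}. It consists of alternating $\su$- and $\sv$-\emph{syllables}, that is, of translated pieces of the two quasi-axes. They have length at least $R-O(1)$ and the Gromov products at the corners are bounded, so the track is a uniform quasi-geodesic. The function
\[ \beta(x):=\limsup_{k\to\infty}\tfrac12\big(d(x,\gamma(-k)o)-d(o,\gamma(-k)o)-d(x,\gamma(k)o)+d(o,\gamma(k)o)\big) \]
is $1$-Lipschitz. Up to $O(1)$, it is the signed distance from $o$ to the point of the track closest to $x$. As $E$ moves the points of the track by a bounded amount, we may replace $\beta(x)$ by its maximum over $Ex$ and assume that $\beta$ is $E$-invariant. We have
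\begin{equation}\label{eq:increment}
\beta(\gamma(k+1)o)-\beta(\gamma(k)o)=3R+O(1).
\end{equation}

\begin{lemma}\label{lem:factor}
Let $R$ be large and $g\in H$.
\begin{enumerate}
\item If $s\in\{a^{\pm1},b^{\pm1}\}$ and $\beta(gso)-\beta(go)\geq2.9R$, then $g\in E\gamma(k)$ and $s=\xi(k)$ for some $k$.
\item If $s$ is formed in the same way from two other members of the sequence, then $\beta(gso)-\beta(go)=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The broken line from $go$ to $gso$ has two syllables. By hyperbolicity, it runs at bounded distance from the track for a length of at least $|\beta(gso)-\beta(go)|-O(1)$. So part 2 follows from \eqref{eq:BF}.

In part 1, the line follows the track in the positive direction, except for end pieces of total length at most $0.1R+O(1)$. By \eqref{eq:BF}, $s$ is $a$ or $b$. Moreover, its $\su$-syllable follows $\sv$-syllables of the track only for a bounded length, and vice versa. So its corner is at bounded distance from the corner inside some letter $\xi(k)$. The longer syllable of $s$ follows a single syllable of the track for a length of at least $1.8R$, which forces $s=\xi(k)$. Write the two corners as $g\mathsf U^jo$ and $\gamma(k)\mathsf U^jo$. Applying \eqref{eq:BF} to both syllables gives $(\gamma(k)\mathsf U^j)^{-1}g\mathsf U^j\in E$. As $\su$ and $\sv$ centralise $E$, we obtain $g\in E\gamma(k)$.
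\end{proof}

\paragraph{Mapping class groups.} The next statement covers all surfaces of genus at least $3$, by cutting off two one-holed tori. It also covers spheres with at least eight punctures.

\begin{proposition}\label{prop:mcg}
Suppose that a multicurve cuts an orientable surface of finite type into three pieces $Y_1,Y_2,Y_3$, none of which is a pair of pants. Then its mapping class group $G$ has property (F).
\end{proposition}

\begin{proof}
The curve graph $X_i$ of $Y_i$ is hyperbolic (\cite{MM1}). The action on it of the mapping class group $H_i$ of the interior of $Y_i$ is WPD (see \cite{BF}; for the Farey graph this is elementary). Choose $\su_i,\sv_i,E_i$ as above. For homeomorphic pieces, we fix an identification and use disjoint pairs from the same sequence. After passing to powers, $\su_i$ and $\sv_i$ lift to elements of $G$ supported in $Y_i$. Define $a_i,b_i$ and $\beta_i$ with $R=N$, and set $L_i=3N$.

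Let $C$ consist of the elements which preserve each $Y_i$ and induce an element of $E_i$ there. It is normalised by the $a_i,b_i$. The twists about the multicurve generate a subgroup of finite index in $C$, so $CA$ is virtually abelian.

Fix a marking $\mathfrak m$. We use the subsurface projections $\pi_Z$ and distances $d_Z$ of \cite{MM2}. The sets $\pi_Z(g\mathfrak m)$ have bounded diameter, are equivariant and depend on $g$ in a coarsely Lipschitz way. Set
\[ \beta(g):=\sum_{i=1}^3\max\beta_i(\pi_{Y_i}(g\mathfrak m)). \]
Each summand is Lipschitz and constant on the cosets $Cg$. The value of the $i$-th summand in $\gamma(x)$ only depends on $x_i$. So \eqref{eq:increment} gives (F1) and (F2).

For (F3), recall that $d_Z(\mathfrak m,\su_j^k\mathfrak m)$ is bounded uniformly in $k$ and in the non-annular subsurface $Z\neq Y_j$. Indeed, this is clear if $Z$ is disjoint from $Y_j$. If $\partial Y_j$ cuts $Z$, it follows from $d_Z(\su_j^k\mathfrak m,\partial Y_j)=d_{\su_j^{-k}Z}(\mathfrak m,\partial Y_j)=O(1)$. If $Z\subsetneq Y_j$, it follows from the bounded geodesic image theorem \cite[Theorem 3.1]{MM2} and the periodicity of the quasi-axis. The same holds for $\sv_j$. An element $s\in\cS\cup\cS^{-1}$ is a product of six such powers, all of which preserve every $Y_j$. Hence $d_Z(\mathfrak m,s\mathfrak m)=O(1)$ unless $Z\in\{Y_1,Y_2,Y_3\}$.

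Now consider the increment of the $i$-th summand of $\beta$ from $g$ to $gs$, and set $Z=g^{-1}Y_i$. By the above, the increment is bounded if $Z$ is none of the $Y_j$. By part 2 of Lemma \ref{lem:factor}, it is bounded if $Z=Y_j$ with $j\neq i$. If $Z=Y_i$, it is at most $3N+O(1)$. So if $\beta(gs)-\beta(g)>0.99\cdot9N$, then $g$ preserves each $Y_i$ and each increment is at least $2.91N-O(1)$. By part 1 of Lemma \ref{lem:factor}, $g\in C\gamma(x)$ and $s=\xi(x)$ for some $x$.
\end{proof}

\paragraph{Linear groups.} Here the role of the subsurface projections is played by a regular geodesic in the symmetric space, together with integrality.

\begin{proposition}\label{prop:sl}
Let $n\geq6$ and $d=\lfloor n/2\rfloor$. A finitely generated group $G\subset\SL_n(\Z)$ which contains a finite index subgroup of $\SL_2(\Z)^d$ has property (F).
\end{proposition}

\begin{proof}
Let $V_1,\ldots,V_d\subset\R^n$ be the coordinate planes of the blocks. Choose $\su,\sv$ for the proper action of $H=\mathrm{GL}_2(\Z)$ on $\HH^2$, so that $E=\{\pm1\}$. Passing to powers, we may assume that their copies in all blocks belong to $G$. Define $a_i,b_i$ and $\beta_i$ in the $i$-th block with $R=iN$, and set $C:=G\cap E^d$.

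Let $X$ be the symmetric space of scalar products of determinant one on $\R^n$, with base point $o$. We scale its metric so that the totally geodesic orbit $\SL_2(\R)^do$ is isometric to $(\HH^2)^d$. The group $C$ fixes this orbit pointwise, and (F1) follows from \eqref{eq:increment}.

The $i$-th track is at bounded distance from a geodesic line $\mathfrak c_i$ in $\HH^2$. With $\varkappa:=(\sum_ii^2)^{1/2}$, the curve $\mathfrak c(t):=(\mathfrak c_i(it/\varkappa))_i$ is a unit speed geodesic. The eigenvalues of its generator are proportional to $\pm1,\ldots,\pm d$, together with $0$ if $n$ is odd. As they are distinct, the lines parallel to $\mathfrak c$ fill a single maximal flat $\mathfrak F$. Let $\mathfrak b_\pm$ be the Busemann functions of $\mathfrak c(\pm\infty)$ which vanish in $\mathfrak c(0)$. Set $\beta:=(\mathfrak b_--\mathfrak b_+)/2$ and $\beta(g):=\beta(go)$. This function is Lipschitz and $C$-invariant. On $(\HH^2)^d$, it equals $\sum_ii\beta_i/\varkappa$ up to a constant. So (F2) holds with $L_i=3i^2N/\varkappa$. Moreover, $L=3\varkappa N$, and $d(o,so)=L+O(1)$ for $s\in\cS\cup\cS^{-1}$.

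It remains to prove (F3). The function $\mathfrak b_++\mathfrak b_-$ is convex and non-negative, vanishes exactly on $\mathfrak F$, and is invariant under the translations along $\mathfrak F$. So it is at least some $\eps>0$ at distance $1$ from $\mathfrak F$. By convexity, its gradient has norm at least $\eps$ beyond that distance, and there
\[ \|\nabla\beta\|^2=1-\tfrac14\|\nabla(\mathfrak b_++\mathfrak b_-)\|^2\leq1-\eps^2/4 . \]
All possible lines $\mathfrak c$ are congruent, so $\eps$ only depends on $n$. Now suppose that $\beta(gs)-\beta(g)>(1-\delta)L$, where $\delta$ is small in terms of $n$. Then the segment $[o,so]$ contains a subsegment $\mathfrak s$ of length at least $L/2$ such that $g\mathfrak s$ lies in the $1$-neighbourhood of $\mathfrak F$, which is convex.

We claim that $g$ permutes the blocks. The segment $[o,so]$ stays at bounded distance from $\SL_n(\Z)o$. Hence, at the points of $\mathfrak s$ and of $g\mathfrak s$, the norms of non-zero integral vectors and bivectors are bounded below. Let $\omega_i$ be a primitive integral bivector of $V_i$. At each point of $\mathfrak F$ the blocks are orthogonal, so the norms of $\omega_1,\ldots,\omega_d$, and of $e_n$ if $n$ is odd, have product one. These norms are therefore bounded above on $g\mathfrak s$. That is, $g^{-1}\omega_i$ has bounded norm on $\mathfrak s$.

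Along $\mathfrak s$, there is an orthogonal basis of $\R^n$ adapted to the blocks in which the norms of the two vectors in $V_j$ vary exponentially, at the rates $\pm j/(2\varkappa)+o(1)$ as $N\to\infty$. If $n$ is odd, the rate for $e_n$ is $0$. So the wedge product of two basis vectors from different blocks has a rate bounded away from $0$. Consider the component of $g^{-1}\omega_i$ orthogonal to $\bigoplus_j\R\omega_j$. It is a combination of such products and is bounded at both ends of $\mathfrak s$, so it is exponentially small in $L$ at the midpoint. As it is integral, it vanishes. Since $g^{-1}\omega_i$ is decomposable and primitive, it equals some $\pm\omega_j$. For odd $n$, the same argument gives $g^{-1}e_n=\pm e_n$. This proves the claim.

So $gV_j=V_{\pi(j)}$ for a permutation $\pi$, and $g$ acts on $(\HH^2)^d$ by permuting the factors and applying elements of $H$. Hence
\[ \beta(gs)-\beta(g)=\sum_j\pi(j)\Delta_j/\varkappa, \]
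where $\Delta_j\leq3jN+O(1)$ is the increment of $\beta_{\pi(j)}$. If $\pi$ is not the identity, then $\sum_jj\pi(j)\leq\varkappa^2-1$. So for $\delta$ small and $N$ large, $\pi$ is the identity and $\Delta_j\geq2.9jN$ for all $j$. Lemma \ref{lem:factor} now gives $g\in C\gamma(x)$ and $s=\xi(x)$ for some $x$.
\end{proof}

\paragraph{The spectral radius.} The conformal measures in \cite{St} belong to the eigenvalue $\rho$, which is smaller than $1$ for the groups above. A free factor transfers our result to this eigenvalue.

\begin{corollary}\label{cor:rho}
Let $G$ be as in Theorem \ref{thm:main}. There is a symmetric admissible measure on $G\ast\Z$, with spectral radius $\rho$, whose simplex of normalised positive $\rho$-harmonic functions is universal. Hence so is the simplex of normalised solutions of $\cL_\varphi^\ast\nu=\rho\nu$ for the associated symmetric group extension.
\end{corollary}

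\begin{proof}
Let $\mu_1$ be the symmetric measure of Theorem \ref{thm:main} and $\mu_2$ the simple random walk on $\Z$. Consider a convex combination $\tilde\mu=\alpha_1\mu_1+\alpha_2\mu_2$ on $G\ast\Z$. The first return kernel of $\rho^{-1}\tilde\mu$ to $G$ has the form $u\delta_{\id}+(1-u)\zeta\mu_1$ with $u\in(0,1)$ and $\zeta>0$. We arrange that $\zeta=1$, using the following facts from \cite[\S 9]{Wo}.

Let $\mathsf G_i(z)=\sum_n\mu_i^{\ast n}(\id)z^n$, with radius of convergence $r_i$. Define $\Phi_i$ by $\mathsf G_i(z)=\Phi_i(z\mathsf G_i(z))$. The function $\Psi_i(t)=\Phi_i(t)-t\Phi_i'(t)$ is positive and strictly decreasing on $[0,r_i\mathsf G_i(r_i))$, with $\Psi_i(0)=1$. Suppose that $\Psi_1(\alpha_1t)+\Psi_2(\alpha_2t)=1$, with both arguments in these intervals. Then $\zeta$ is the solution of $\zeta\mathsf G_1(\zeta)=\alpha_1t$.

In our case $r_1>1$, and $\Psi_2(t)=(1+t^2)^{-1/2}$ on $[0,\infty)$. Set $t_1=\mathsf G_1(1)$, solve $\Psi_2(t_2)=1-\Psi_1(t_1)$, and take $\alpha_i=t_i/(t_1+t_2)$. Then $\zeta=1$.

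Write the elements of $G\ast\Z$ as $gy$, where $g\in G$ and $y$ is empty or a reduced word beginning in $\Z$. Let $\mathsf F(y)$ be the $\rho^{-1}\tilde\mu$-weight of the paths from $y$ which end at their first visit to $\id$. Every positive $\rho$-harmonic function satisfies $h(gy)\geq h(g)\mathsf F(y)$. So the normalised ones with equality for all $g$ and $y$ form a closed face. Since $\zeta=1$, a function satisfying all these equalities is $\rho$-harmonic if and only if its restriction to $G$ is $\mu_1$-harmonic. Hence this face is affinely homeomorphic to $\cH(G,\mu_1)$.
\end{proof}

\end{document}
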